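\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{Character sums and Kloosterman sums over small boxes to prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We break the Burgess barrier $p^{\frac14}$ for character sums at norm forms. If a prime $p$ splits completely in a fixed number field of degree $n$ then there is a power saving in
$$\sum_{x\in B}\chi(N(x))$$
for every box $B$ of side at least $p^{\frac1n+\epsilon}$, wherever it lies. The same range is obtained for incomplete Kloosterman sums and for almost all products of linear forms. For each $\epsilon>0$ there are fields in which side $p^\epsilon$ is enough for every prime $p$.
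\end{abstract}

\section{Introduction}

Let $\chi$ be a non-principal character modulo a prime $p$ and let $F$ be an integral form in $n$ variables. By a box of side $H$ we mean a product of $n$ sets, each consisting of $H$ consecutive integers. A classical problem is to decide how small a box $B$ can be if the sum
\begin{equation}\label{formsum}
\sum_{x\in B}\chi(F(x))
\end{equation}
is to be $O(H^np^{-\delta})$ for some $\delta>0$, uniformly in the position of $B$. Unless $F$ is degenerate modulo $p$, it is believed that $H\geq p^\epsilon$ suffices.

Completing the sum leads to the condition $H\geq p^{\frac12+\epsilon}$. For $F(x)=x$, Burgess \cite{burgess62} replaced this by
\begin{equation}\label{barrier}
H\geq p^{\frac14+\epsilon},
\end{equation}
and for intervals in general position this range has not been extended. The zero-free half-plane announced in \cite{openai} bears on intervals which begin at the origin, but not on arbitrary ones.

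In several variables the forms which have received most attention are those that factor into linear forms over $\overline{\F}_p$. Davenport and Lewis \cite{dl} considered the norm form of $\F_{p^n}$. After an improvement by Chang \cite{chang}, the range (\ref{barrier}) was reached in that case by Konyagin \cite{konyagin}. Products of $n$ independent linear forms over $\F_p$ go back to Burgess \cite{burgess68}, and for these (\ref{barrier}) is due to Bourgain and Chang \cite{bc}. Chu \cite{chu1} has obtained the same range for more general forms which split over $\overline{\F}_p$. For forms with no such structure, Pierce and Xu \cite{px} proved a result with exponent $\frac12-\frac1{2(n+1)}$. Very recently Chu \cite{chu2} went beyond (\ref{barrier}) for certain polynomials of degree $k$ in a large number of variables. Her exponent is $\frac1{k-1}$, and it comes from a reduction to additive character sums.

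Less is known when $\chi$ is replaced by a Kloosterman fraction. Burgess's argument depends on multiplicativity, and for a power saving on a box in general position one has had to fall back on completion.

The situation is quite different for moduli with many small prime factors. Heath-Brown \cite{rhb} showed that a factor of the modulus can be removed from a sum by differencing along its multiples. By repeating this step Graham and Ringrose \cite{gr} handled intervals of length $q^\epsilon$ for sufficiently smooth $q$. Versions for arbitrary periodic factors were given by Blomer and Mili\'cevi\'c \cite{bm} and Irving \cite{irving}, and S\"ohne \cite{sohne} used factorisations of an ideal to bound Hecke $L$-functions.

We will show that in several variables differencing is available for a prime modulus, the necessary factors being supplied by the form. Let $K$ be a number field of degree $n$ with ring of integers $\OO$. We fix an integral basis $\omega_1,\ldots,\omega_n$ and use it to identify $\OO$ with $\Z^n$. For any Dirichlet character $\chi$ modulo $p$ and any $a,b\in\OO$ we put
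$$S=\sum_{\substack{x\in B\\ (x,p)=1}}\chi(N(x))\,e_p(\Tr(a\overline x+bx)),$$
where $x\overline x\equiv1\pmod p$ and $e_p(t)=e^{2\pi it/p}$. When $a=b=0$ this is (\ref{formsum}) for the norm form of $K$. When $\chi$ is principal it is an incomplete Kloosterman sum.

\begin{thm}\label{fieldthm}
Let $p$ be unramified in $K$ and let $f_1\geq\ldots\geq f_g$ be the residue degrees of the primes above it, with the convention that $f_2=0$ if $g=1$. Put
$$\theta=\frac1n\max\left(\frac{f_1}2,f_2\right).$$
Assume that $\chi$ is non-principal or that $a$ is coprime to $p$. If $0<\epsilon\leq1$ and $B$ has side $H\geq p^{\theta+\epsilon}$ then
$$S\ll H^np^{-\epsilon/2^{g+1}}.$$
The implied constant depends only on $K$ and its basis.
\end{thm}

If $p$ splits completely then $\theta=\frac1n$. Thus (\ref{barrier}) is improved, for a positive proportion of primes, in every field of degree at least $5$. If $K$ is Galois and the elements of its group have order at most $e$ then $\theta\leq e/n$ for all unramified primes. For instance we have $\theta\leq\frac18$ in $\Q(\sqrt2,\sqrt3,\sqrt5,\sqrt7)$, and $\theta\leq2^{1-r}$ in a multiquadratic field of degree $2^r$. For Kloosterman sums the theorem goes below the exponent $\frac12$ unless $p$ is inert or is a product of two primes of equal degree.

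Our second result concerns the sums of Burgess and of Bourgain and Chang, in which the linear forms may vary freely with $p$. For a nonzero linear form $L$ in $n$ variables over $\F_p$, let $w(L)$ be the least integer $R$ such that $L$ takes every value on $\Z^n\cap[-R,R]^n$.

\begin{thm}\label{linearthm}
Let $L_0,\ldots,L_m$ be nonzero linear forms in $n$ variables over $\F_p$, none of $L_1,\ldots,L_m$ being a multiple of $L_0$. Let $\chi$ be non-principal and let $F_1,\ldots,F_m:\F_p\to\C$ satisfy $|F_j|\leq1$. If $0<\epsilon\leq1$ and $B$ has side $H\geq w(L_0)p^\epsilon$ then
$$\sum_{x\in B}\chi(L_0(x))\prod_{j=1}^mF_j(L_j(x))\ll_{m,n}H^np^{-\epsilon/2^{m+2}}.$$
\end{thm}

By Lemma \ref{typical} below, almost all forms have $w(L_0)\leq p^{\frac1n+\epsilon}$. A single such factor therefore gives the exponent $\frac1n$ in (\ref{formsum}), whatever the remaining linear factors are, provided that none of them is proportional to it. In the generality of Theorem \ref{linearthm} this exponent is optimal. Indeed, if $H^n\leq p$ then $L_1=x_1+Hx_2+\ldots+H^{n-1}x_n$ is injective on $B$, so that $F_1$ can be chosen to destroy all cancellation.

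The savings in these two theorems decrease with the number of factors. On slightly larger boxes we can save a fixed power of the volume, uniformly in the field. Write $|x|$ for the largest absolute value of a coordinate of $x$, and let $\kappa\geq1$ be such that $|x\omega_i|\leq\kappa|x|$ for all $x\in\OO$ and all $i$.

\begin{thm}\label{uniformthm}
For $0<\epsilon\leq1$ there are $\delta\in(0,1)$ and $p_0$, depending only on $\epsilon$, with the following property. Let $p\geq\max(p_0,(n\kappa)^{8/\epsilon})$ be unramified in $K$, with all residue degrees at most $\epsilon n/8$. Assume that $\chi$ is non-principal or that the ideal $(a,p)$ has norm at most $p^{n/2}$. If $B$ has side $H\in[p^\epsilon,p]$ then
$$|S|\leq H^np^{-\delta n}.$$
\end{thm}

This is strong enough to detect individual congruences.

\begin{thm}\label{countthm}
Let $\epsilon$, $\delta$, $K$, $p$ and $B$ be as in Theorem \ref{uniformthm}.
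\begin{enumerate}
\item If $\delta n\geq2$ and $p\nmid c$ then
$$\#\{x\in B:N(x)\equiv c\pmod p\}=\frac{H^n}p\left(1+O(p^{-\epsilon/2})\right).$$
\item Let $n$ be a power of $2$, let $\OO=\Z[X]/(X^n+1)$ with the basis $1,X,\ldots,X^{n-1}$, so that $\kappa=1$, and let $p\equiv1\pmod{2n}$. Choose $x$ uniformly from the elements of $B$ coprime to $p$. If $1\leq r\leq\delta n/2$ then the first $r$ coefficients of $\overline x$ take any prescribed values modulo $p$ with probability
$$p^{-r}\left(1+O(p^{-\delta n/2})\right).$$
\end{enumerate}
The implied constants are absolute.
\end{thm}

The rings in the second part are those used in lattice cryptography. Stehl\'e and Steinfeld \cite{ss} showed that a quotient of two random elements is close to uniform once their size is somewhat larger than $p^{\frac12}$. Our result applies to much shorter elements. When $H$ is about $p^\epsilon$ the number of coefficients is optimal up to the value of $\delta$, since there are only $H^n$ choices for $x$.

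We should be clear about what is not proved. We do not reach $H\geq p^\epsilon$ for every $\epsilon$ in any one field. We do not improve (\ref{barrier}) for inert primes or in degree at most $4$. We also say nothing new about $F=x_1\cdots x_n$, for which (\ref{formsum}) is a product of one-dimensional sums. In particular, dispensing with the hypothesis on $w(L_0)$ would require an improvement of Burgess's original theorem.

We use $\E$ to denote the average over a finite set. A function on a quotient of $\Z^n$ is also regarded as a function on $\Z^n$.

\section{Differencing}

For a complex-valued function $G$ on an abelian group we write
$$G(y;z_1,\ldots,z_k)=\prod_{I\subseteq\{1,\ldots,k\}}\mathcal C^{|I|}G(y+z_I),\qquad z_I=\sum_{i\in I}z_i,$$
where $\mathcal C$ is complex conjugation. The first lemma removes $k$ periodic factors at once. It is the iterated differencing of \cite{gr,irving}, arranged as a Cauchy--Schwarz inequality of the kind used by Gowers \cite{gowers}.

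\begin{lem}\label{diff}
Let $k\geq1$ and let $G_0,\ldots,G_k:\Z^n\to\C$ be bounded by $1$, with product $\Phi$. For $1\leq j\leq k$ let $A_j$ be a finite nonempty set of periods of $G_j$. For $x\in\Z^n$ put
$$D(x)=\E_{h_j,h_j'\in A_j}G_0(x+h_1+\ldots+h_k;h_1'-h_1,\ldots,h_k'-h_k).$$
Then
$$\left|\E_{h_j\in A_j}\Phi(x+h_1+\ldots+h_k)\right|^{2^k}\leq D(x).$$
If $k\geq2$ this remains true when the summand is multiplied by $e^{2\pi i\xi\cdot(h_1+\ldots+h_k)}$, for any real vector $\xi$.
\end{lem}

\begin{proof}
Let $u,b_1,\ldots,b_k$ be functions on $A_1\times\ldots\times A_k$, where $|b_j|\leq1$ and $b_j$ does not depend on $h_j$. We claim that
\begin{equation}\label{box}
\left|\E_hu(h)b_1(h)\cdots b_k(h)\right|^{2^k}\leq\E_{h,h'}\prod_{I\subseteq\{1,\ldots,k\}}\mathcal C^{|I|}u(h^I).
\end{equation}
Here $h^I$ has $j$th entry $h_j'$ for $j\in I$ and $h_j$ otherwise. When $k=1$ the function $b_1$ is constant and the claim is clear.

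For $k\geq2$ write $h=(\tilde h,h_k)$. Cauchy's inequality in $\tilde h$ removes $b_k$, and shows that the square of the absolute value of the average is at most
$$\E_{h_k,h_k'}\left|\E_{\tilde h}u(\tilde h,h_k)\overline{u(\tilde h,h_k')}\prod_{j<k}b_j(\tilde h,h_k)\overline{b_j(\tilde h,h_k')}\right|.$$
We raise this to the power $2^{k-1}$, use H\"older's inequality, and apply the case $k-1$ to the inner average. This gives (\ref{box}).

The lemma follows on taking $u=G_0(x+\sum h_i)$ and $b_j=G_j(x+\sum h_i)$. If $k\geq2$ then each factor $e^{2\pi i\xi\cdot h_i}$ may be absorbed into some $b_j$ with $j\neq i$.
\end{proof}

There are two ways to introduce the shifts $h_j$ into a sum over a box. The simpler is to note that, if $|\Phi|\leq1$ and $B$ has side $H$, then
\begin{equation}\label{shift}
\left|\E_{x\in B}\Phi(x+s)-\E_{x\in B}\Phi(x)\right|\leq\frac{2n|s|}H.
\end{equation}
This can never save more than a factor $H$, which is too little for Theorem \ref{uniformthm}. The next lemma avoids the boundary term.

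\begin{lem}\label{exact}
In the situation of Lemma \ref{diff}, suppose that $k\geq2$ and that $|h|\leq H/k$ for all $h\in A_1\cup\ldots\cup A_k$. For any box $B$ of side $H$ we have
$$\left|\sum_{x\in B}\Phi(x)\right|\leq\bigl(3H(1+\log H)\bigr)^n\sup_xD(x)^{1/2^k}.$$
\end{lem}

\begin{proof}
Let $s=h_1+\ldots+h_k$, so that $|s|\leq H$. If $B^+$ is the box of side $3H$ with the same centre as $B$ then
$$\sum_{x\in B}\Phi(x)=\sum_{x\in B^+}\E_{h_j\in A_j}\Phi(x+s)1_B(x+s).$$
For each $x$, Fourier inversion gives
$$1_B(x+s)=\int_{[0,1]^n}c_x(\xi)e^{2\pi i\xi\cdot s}\,d\xi,$$
in which $c_x$ is a product of $n$ geometric series of length $H$. Consequently
$$\int_{[0,1]^n}|c_x(\xi)|\,d\xi\leq\left(2\int_0^{1/2}\min\left(H,\frac1{2t}\right)dt\right)^n=(1+\log H)^n.$$
It remains to apply the last part of Lemma \ref{diff} for each $x$ and $\xi$.
\end{proof}

\section{Short Periods}

In order to use Lemma \ref{diff} we need short vectors which are periods of one factor but not of another. We also need to know that a box is not concentrated in a single residue class.

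\subsection{Ideals}

\begin{lem}\label{ideals}
Let $\fa$ be a nonzero ideal of $\OO$ and put $R=n\kappa N(\fa)^{1/n}$.
\begin{enumerate}
\item Every residue class modulo $\fa$ contains an element with $|x|\leq R$.
\item If $\fp$ is a prime not dividing $\fa$ then there is an $h\in\fa\setminus\fp$ with $|h|\leq R$.
\item A box of side $Y$ contains $O_{n,\kappa}(1+Y^n/N(\fa))$ elements of any one class modulo $\fa$.
\end{enumerate}
\end{lem}

\begin{proof}
By the pigeonhole principle $\fa$ contains some $v\neq0$ with $|v|\leq N(\fa)^{1/n}$. The elements $v\omega_1,\ldots,v\omega_n$ lie in $\fa$, are linearly independent and have size at most $R/n$. Expressing an element of $\OO$ as a real combination of them and rounding the coefficients, we can reduce it modulo $v\OO$ to have size at most $R$. This proves the first claim. It also shows that the group $\fa$ is generated by elements of size at most $R$. These cannot all lie in $\fp$, which gives the second claim.

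If $0\neq x\in\fa$ then Hadamard's inequality, applied to the matrix of multiplication by $x$, yields
$$N(\fa)\leq|N(x)|\leq(n\kappa|x|)^n.$$
Distinct members of a class are therefore at least $N(\fa)^{1/n}/(n\kappa)$ apart, and the third claim follows.
\end{proof}

\subsection{Linear Forms}

\begin{lem}\label{forms}
Let $L$ be a nonzero linear form in $n$ variables over $\F_p$ and put $R=w(L)$.
\begin{enumerate}
\item If the form $L'$ is not a multiple of $L$ then there is an $h\in\Z^n$ with $|h|\leq4R$, $L'(h)=0$ and $L(h)\neq0$.
\item On a box of side $Y$, the form $L$ takes each value at most $(Y+2R)^n/p$ times.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that no such $h$ exists. Then there is a function $\tau$ for which $L(x)=\tau(L'(x))$ whenever $|x|\leq2R$. Since $L$ takes $p$ values on the cube $|x|\leq R$, so does $L'$. Any two elements of $\F_p$ can thus be written as $L'(x)$ and $L'(y)$ with $|x|,|y|\leq R$, and we have
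$$\tau(L'(x)+L'(y))=L(x+y)=\tau(L'(x))+\tau(L'(y)).$$
Hence $\tau$ is multiplication by a constant $c$. Evaluating at the unit vectors we find that $L=cL'$. As $L\neq0$, this contradicts the hypothesis on $L'$.

For the second part choose $p$ vectors of size at most $R$ at which $L$ takes distinct values. Translating a fibre in the box by these vectors produces $p$ disjoint sets, all contained in a box of side $Y+2R$.
\end{proof}

The following lemma justifies the remark made after Theorem \ref{linearthm}.

\begin{lem}\label{typical}
Let $R$ be an integer with $1\leq R<p$. All but a proportion $2p/R^n$ of the linear forms in $n$ variables over $\F_p$ are nonzero and satisfy $w(L)\leq R$.
\end{lem}

\begin{proof}
Let $A=\{0,\ldots,R\}^n$, let $M=\#A$, and let $r_L(y)$ count the $x\in A$ with $L(x)=y$. Two distinct points of $A$ have the same image under a proportion $1/p$ of all forms. Therefore
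$$\E_L\sum_{y\in\F_p}\left(r_L(y)-\frac Mp\right)^2=M+\frac{M(M-1)}p-\frac{M^2}p\leq M.$$
If $\#L(A)\leq p/2$ then the inner sum is at least $M^2/(2p)$, so this happens for a proportion at most $2p/M$ of the forms. For the others we have $L(A)-L(A)=\F_p$, whence $w(L)\leq R$.
\end{proof}

\section{Complete Sums}

Let $\F$ be a finite field with $Q$ elements. We consider the functions given by $\phi(0)=0$ and
\begin{equation}\label{local}
\phi(y)=\eta(y)\psi(\alpha y^{-1}+\beta y)\qquad(y\neq0),
\end{equation}
where $\eta$ is a multiplicative character, $\psi$ is a nontrivial additive character and $\alpha,\beta\in\F$. We call $\phi$ \emph{admissible} if $\eta$ is nontrivial or $\alpha\neq0$.

If $p$ is unramified then $\OO/p\OO$ is the product of the fields $\OO/\fp$ for $\fp\mid p$. Modulo $p$, the norm is the product of the norms from these fields and the trace is the sum of their traces. It follows that
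\begin{equation}\label{factor}
S=\sum_{x\in B}\prod_{\fp\mid p}\phi_\fp(x),
\end{equation}
where $\phi_\fp$ is a function on $\OO/\fp$ of the shape (\ref{local}). The norm between finite fields is surjective, so $\phi_\fp$ is admissible if $\chi$ is non-principal or $\fp\nmid a$.

We require Weil's bound \cite{weil} for mixed sums, in the following form (see Castro and Moreno \cite{cm}). Let $U\neq0$ and $V$ be rational functions over $\F$ whose numerators and denominators have degree at most $d$. Suppose that $V$ has a simple pole, or that $\eta$ is nontrivial and $U$ has a simple zero. Then
\begin{equation}\label{weilbound}
\sum_y\eta(U(y))\psi(V(y))\ll_dQ^{\frac12},
\end{equation}
where the zeros of $U$ and the poles of $U$ and $V$ are omitted.

We say that $(z_1,\ldots,z_k)\in\F^k$ is \emph{good} if $z_I\neq0$ for every nonempty $I\subseteq\{1,\ldots,k\}$.

\begin{lem}\label{complete}
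If $\phi$ is admissible, $k\geq1$ and $(z_1,\ldots,z_k)$ is good then
$$\sum_{y\in\F}\phi(y;z_1,\ldots,z_k)\ll_kQ^{\frac12}.$$
\end{lem}

\begin{proof}
Away from the points $-z_I$ the summand is $\eta(U(y))\psi(V(y))$, with
$$U(y)=\prod_I(y+z_I)^{(-1)^{|I|}},\qquad V(y)=\sum_I(-1)^{|I|}\left(\frac\alpha{y+z_I}+\beta(y+z_I)\right).$$
Only the empty set has $z_I=0$. Hence $U$ has a simple zero at the origin, and $V$ has a simple pole there if $\alpha\neq0$. We may therefore use (\ref{weilbound}).
\end{proof}

Averaging over the shifts gives a bound for a Gowers norm. Much more general results of this type, over prime fields, are due to Fouvry, Kowalski and Michel \cite{fkmgowers}.

\begin{lem}\label{gowersnorm}
For each $k\geq1$ there is a constant $C_k\geq1$, depending only on $k$, with the following property. Let $\fq$ be a product of $l$ distinct primes of $\OO$, and let $G=\prod_{\fp\mid\fq}\phi_\fp$ with every $\phi_\fp$ admissible. Then
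$$\left|\E_{y,z_1,\ldots,z_k\in\OO/\fq}G(y;z_1,\ldots,z_k)\right|\leq C_k^lN(\fq)^{-\frac12}.$$
\end{lem}

\begin{proof}
By the Chinese Remainder Theorem the average is the product of the corresponding averages over the fields $\OO/\fp$. In each of these a proportion at most $2^k/N(\fp)$ of the tuples fail to be good. We estimate those trivially and apply Lemma \ref{complete} to the rest.
\end{proof}

\section{Theorems \ref{fieldthm} and \ref{linearthm}: A Common Estimate}

Both theorems are special cases of the next lemma, whose proof is postponed to the following section.

\begin{lem}\label{main}
Let $\F$ be a field of characteristic $p$ with $Q$ elements, let $\lambda:\Z^n\to\F$ be additive and let $\phi$ be admissible on $\F$. Let $G_1,\ldots,G_m:\Z^n\to\C$ be bounded by $1$, where $m\geq0$. Let $T$ and $H$ be integers with $2\leq T\leq\min(p,H)$, let $C\geq1$, and make the following assumptions.
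\begin{enumerate}
\item Each $G_j$ has a period $h_j$ with $\lambda(h_j)\neq0$ and $|h_j|\leq CH/T^2$.
\item In any box of side at least $H/T$, each fibre of $\lambda$ contains a proportion at most $CT^{-1}Q^{-\frac12}$ of the points.
\end{enumerate}
Then, for any box $B$ of side $H$,
$$\sum_{x\in B}\phi(\lambda(x))\prod_{j=1}^mG_j(x)\ll_{C,m,n}H^nT^{-1/2^{m+1}}.$$
\end{lem}

In both applications we take $T=\lceil p^{\epsilon/2}\rceil$. Since $\epsilon\leq1$ and $H$ is an integer with $H\geq p^\epsilon$, we have $2\leq T\leq\min(p,H)$. We also have
$$p^{\epsilon/2}\leq T\leq2p^{\epsilon/2}\leq2p^{\frac12}.$$

For Theorem \ref{fieldthm}, let $\fp_1,\ldots,\fp_g$ be the primes above $p$, with $N(\fp_j)=p^{f_j}$. We use (\ref{factor}), taking $\lambda$ to be reduction modulo $\fp_1$ and $\phi=\phi_{\fp_1}$. The remaining $m=g-1$ factors play the part of the $G_j$. For $j\geq2$, Lemma \ref{ideals} provides an element of $\fp_j\setminus\fp_1$ of size at most
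$$n\kappa p^{f_2/n}\leq n\kappa Hp^{-\epsilon}\leq4n\kappa H/T^2,$$
so the first assumption holds. By the same lemma a fibre occupies a proportion $O(Y^{-n}+Q^{-1})$ of a box of side $Y$, where $Q=p^{f_1}$. If $Y\geq H/T$ then
$$Y^n\gg p^{f_1/2+n\epsilon/2}\gg Q^{\frac12}T,$$
and in addition $Q\geq Q^{\frac12}p^{\frac12}\gg Q^{\frac12}T$. The second assumption therefore holds with a constant depending only on $n$ and $\kappa$. We conclude that
$$S\ll H^nT^{-1/2^g}\leq H^np^{-\epsilon/2^{g+1}},$$
which is Theorem \ref{fieldthm}.

For Theorem \ref{linearthm} we take $\F=\F_p$, $\lambda=L_0$, $\phi=\chi$ and $G_j=F_j\circ L_j$. Lemma \ref{forms} gives suitable periods of size at most
$$4w(L_0)\leq4Hp^{-\epsilon}\leq16H/T^2.$$
If $Y\geq H/T$ then $Y\geq w(L_0)/2$. The second part of Lemma \ref{forms} then shows that a fibre occupies a proportion at most $5^n/p\ll_nT^{-1}p^{-\frac12}$ of a box of side $Y$. Lemma \ref{main} now gives Theorem \ref{linearthm}.

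\section{Proof of Lemma \ref{main}}

Let $\Phi(x)$ denote the summand and put $\sigma=CT^{-1}Q^{-\frac12}$. Implied constants in this section may depend on $C$, $m$ and $n$.

We first remove the factors $G_j$. If $1\leq t_j\leq T$ then $|\sum t_jh_j|\ll H/T$, so (\ref{shift}) gives
$$\E_{x\in B}\Phi(x)=\E_{x\in B}\ \E_{1\leq t_j\leq T}\Phi(x+t_1h_1+\ldots+t_mh_m)+O(T^{-1}).$$
We use H\"older's inequality in $x$, followed by Lemma \ref{diff} with $G_0=\phi\circ\lambda$ and $A_j=\{h_j,2h_j,\ldots,Th_j\}$. After moving the average over $x$ to the inside we obtain
\begin{equation}\label{afterdiff}
\left|\E_{x\in B}\Phi(x)\right|^{2^m}\ll T^{-1}+\E_{1\leq t_j,t_j'\leq T}\left|\E_{x\in B}\Psi_{t,t'}(\lambda(x))\right|,
\end{equation}
where
$$\Psi_{t,t'}(y)=\phi\Bigl(y+\sum_jt_j\lambda(h_j);z_1,\ldots,z_m\Bigr),\qquad z_j=(t_j'-t_j)\lambda(h_j).$$
When $m=0$ this holds trivially with $\Psi=\phi$, and the empty tuple is good.

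Since $\lambda(h_j)\neq0$ and $T\leq p$, distinct values of $t_j'$ give distinct values of $z_j$ when the other variables are fixed. For each nonempty $I$ the equation $z_I=0$ thus holds for a proportion at most $1/T$ of the pairs $t,t'$. Tuples which are not good therefore contribute $O(T^{-1})$ to (\ref{afterdiff}).

Now fix $t,t'$ for which $(z_1,\ldots,z_m)$ is good, and write $\Psi=\Psi_{t,t'}$. We treat the remaining average by the sliding-sum method of Fouvry, Kowalski and Michel \cite{fkmslide}. Let $B'=\{1,\ldots,\lceil H/T\rceil\}^n$. A second use of (\ref{shift}) shows that
$$\E_{x\in B}\Psi(\lambda(x))=W+O(T^{-1}),\qquad W=\E_{x\in B}\ \E_{x'\in B'}\Psi(\lambda(x)+\lambda(x')).$$
By Cauchy's inequality, and the second assumption applied to $B$, we have
\begin{eqnarray*}
|W|^2&\leq&\sigma\sum_{y\in\F}\left|\E_{x'\in B'}\Psi(y+\lambda(x'))\right|^2\\
&=&\sigma\E_{x',x''\in B'}\sum_{y\in\F}\phi(y;z_1,\ldots,z_m,\lambda(x''-x')).
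\end{eqnarray*}
The tuple in the last line is good unless $\lambda(x''-x')=-z_I$ for some $I\subseteq\{1,\ldots,m\}$. By the second assumption, now applied to $B'$, this occurs for a proportion at most $2^m\sigma$ of the pairs $x',x''$. For those pairs the sum over $y$ has size at most $Q$, and for the others we use Lemma \ref{complete}. Hence
$$|W|^2\ll\sigma\left(\sigma Q+Q^{\frac12}\right)\ll T^{-1}.$$
The right-hand side of (\ref{afterdiff}) is therefore $O(T^{-\frac12})$, and the lemma follows.

\section{Proof of Theorem \ref{uniformthm}}

We let
$$k=\lceil4/\epsilon\rceil+1,\qquad\delta=\frac\epsilon{2^{k+5}},$$
and choose $p_0$ so that every $p\geq p_0$ satisfies
\begin{equation}\label{pzero}
p^{\epsilon/8}\geq k\quad\text{and}\quad3C_k(1+\log p)\leq p^\delta.
\end{equation}
The idea is to remove many primes in each differencing step, so that the number of steps does not grow with $n$. We say that a divisor of $p\OO$ has degree $d$ if its norm is $p^d$.

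By hypothesis, the primes $\fp\mid p$ at which $\phi_\fp$ is admissible have total degree at least $n/2$, and each has degree at most $\epsilon n/8$. Multiplying them together one at a time, we reach an ideal $\fq_0$ whose degree lies in $[\epsilon n/8,\epsilon n/4]$. We collect all the other primes above $p$ into groups, closing a group as soon as its degree reaches $\epsilon n/4$. This produces at most $k$ groups, each of degree at most $\epsilon n/2$. After inserting unit ideals if necessary we have
$$p\OO=\fq_0\fq_1\cdots\fq_k,\qquad N(\fq_0\fq_j)\leq p^{3\epsilon n/4}\quad(1\leq j\leq k).$$
Put $G_j=\prod_{\fp\mid\fq_j}\phi_\fp$.

For $j\geq1$ the ideals $\fq_0$ and $\fq_j$ are coprime. Applying the first part of Lemma \ref{ideals} to $\fq_0\fq_j$, we find a complete set of residues $A_j$ modulo $\fq_0$ which lies in $\fq_j$ and whose members have size at most
$$n\kappa p^{3\epsilon/4}\leq p^{7\epsilon/8}\leq H/k.$$
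These sets satisfy the conditions of Lemma \ref{exact}. As the $h_j$ and $h_j'$ run over $A_j$, the tuple
$$(x+h_1+\ldots+h_k,h_1'-h_1,\ldots,h_k'-h_k)$$
is uniformly distributed on $(\OO/\fq_0)^{k+1}$. Lemma \ref{gowersnorm} thus gives
$$D(x)\leq C_k^nN(\fq_0)^{-\frac12}\leq C_k^np^{-\epsilon n/16}$$
for every $x$. Recalling that $H\leq p$ and using (\ref{pzero}), we deduce that
$$|S|\leq\bigl(3C_kH(1+\log p)\bigr)^np^{-\epsilon n/2^{k+4}}\leq H^np^{-\delta n}.$$

\section{Proof of Theorem \ref{countthm}}

Let $M$ be the number of $x\in B$ which are coprime to $p$. For each $\fp\mid p$ some $\omega_i$ lies outside $\fp$. Since $H\leq p$, every line of $B$ in the direction of that $\omega_i$ contains at most one element of $\fp$. There are at most $n$ such primes, so
\begin{equation}\label{units}
0\leq H^n-M\leq nH^{n-1}\leq H^np^{-\epsilon/2}.
\end{equation}
In particular $M\geq H^n/2$, by (\ref{pzero}).

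For the first part we detect the congruence $N(x)\equiv c\pmod p$ with Dirichlet characters. Theorem \ref{uniformthm}, with $a=b=0$, applies to each non-principal character. The number of solutions is therefore
$$\frac M{p-1}+O(H^np^{-\delta n}).$$
The stated formula follows from (\ref{units}) and the assumption that $\delta n\geq2$.

For the second part, observe that $\Tr(1)=n$ and that $\Tr(X^i)=0$ for $0<|i|<n$. Let $t_0,\ldots,t_{r-1}$ be integers, not all divisible by $p$. For $y=\sum y_iX^i$ we then have
$$\sum_{i<r}t_iy_i\equiv\Tr(ay)\pmod p,\qquad a=\overline n\sum_{i<r}t_iX^{-i}.$$
The primes above $p$ correspond to the $n$ roots of $X^n+1$ in $\F_p$. Modulo $p$, the element $X^{r-1}a$ is a nonzero polynomial of degree less than $r$, so fewer than $r$ of these primes divide $a$. Hence $(a,p)$ has norm at most $p^{n/2}$, and Theorem \ref{uniformthm} applies with $\chi$ principal and $b=0$.

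Detecting the $r$ congruences with additive characters, we find that the number of $x\in B$ for which $\overline x$ exists and has the prescribed coefficients is
$$Mp^{-r}+O(H^np^{-\delta n})=Mp^{-r}\left(1+O(p^{r-\delta n})\right).$$
As $r\leq\delta n/2$, the result follows on dividing by $M$.

\end{document}
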